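# Chern's conjecture with $T^6$-symmetry and dimension-free obstructions to positive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two connectedness theorems for the singular set of an isometric torus action in positive curvature. They require no submanifold of small codimension, so they control the topology of the manifold under rank bounds that do not depend on its dimension. We deduce that Chern's conjecture on fundamental groups holds with $T^6$-symmetry, and that no symmetric space of higher rank has a positively curved metric with $T^6$-symmetry. A simply connected odd-dimensional positively curved manifold with $T^d$-symmetry, $d\ge6$, is $(d-5)$-connected. In even dimensions, for $d\ge8$, the Euler characteristic and the rational cohomology through degree $d-7$ are those of a rank one symmetric space.

## 1. Introduction

Throughout, $M^n$ is a closed connected Riemannian manifold of positive sectional curvature. A torus $T$ of dimension $d$, with Lie algebra $\mathfrak t$, acts on $M$ effectively and isometrically.

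Kennard [K1] proved that if $M$ is simply connected and $d\ge2\log_2n+c/2-1$, then $H^*(M;\mathbb Q)$ is four-periodic up to degree $c$. He applied this to the low Betti numbers of $M$ and to two conjectures. Chern's conjecture says that abelian subgroups of $\pi_1(M)$ are cyclic. The generalized Hopf conjecture says that no symmetric space of rank at least two admits positive curvature. We prove both conjectures when $d\ge6$, in all dimensions, and we remove the dependence on $n$ from the low-degree obstruction.

**Theorem A.** *If $d\ge6$, then every abelian subgroup of $\pi_1(M)$ is cyclic and every element of order two is central. Consequently $\pi_1(M)$ acts freely on a sphere.*

**Theorem B.** *Let $M$ be simply connected, $n$ odd and $d\ge6$. Then:*

1. *the fixed set of each element of $T$ is connected or empty;*
2. *the fixed set of each subtorus of dimension at least $3$ is an integral homology sphere or empty;*
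3. *$M$ is $(d-5)$-connected.*

**Theorem C.** *Let $M$ be simply connected, $n$ even and $d\ge8$. Then there is $P\in\{S^n,\mathbb{CP}^{n/2},\mathbb{HP}^{n/4}\}$ such that $\chi(M)=\chi(P)$ and the rings $H^*(M;\mathbb Q)$ and $H^*(P;\mathbb Q)$ agree in degrees at most $d-7$. If $P=S^n$, then $M$ is $(d-5)$-connected.*

**Theorem D.** *Let $M$ be simply connected and $d\ge6$.*

1. *If $n$ is odd and $M$ is rationally elliptic, then $M$ is a rational homology sphere.*
2. *$M$ is not homotopy equivalent to a compact symmetric space of rank at least two.*

The new geometric input is the following theorem. We identify $X\in\mathfrak t$ with its Killing field, write $e^X\in T$ for its exponential, and let $S$ be the unit sphere of an inner product on $\mathfrak t$.

**Theorem E.**

1. *The inclusion of $Z=\{(x,X)\in M\times S: X(x)=0\}$ in $M\times S$ is $(d-2)$-connected.*
2. *If $M$ is simply connected and $d\ge3$, then $I=\{(x,X)\in M\times\mathfrak t: e^Xx=x\}$ is connected.*

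### Previous results

*Fundamental groups.* Chern's conjecture is false in general. Shankar's counterexample [S] is homogeneous under $SU(3)$, so Theorem A fails for $d=2$. The conjecture was known under rank bounds linear in $n$ [W, FRW]. Weaker restrictions were known under logarithmic bounds [K1, K2].

*Fixed components.* Kennard, Wiemeler and Wilking [KWW1] determined the rational cohomology of the fixed components of a $T^5$-action, and deduced $\chi(M)>0$ in even dimensions. Nienhaus [N] lowered the rank to $4$, and Nienhaus and Wulle [NW] to $3$. We use these theorems.

*The manifold itself.* To my knowledge, every earlier computation of the cohomology of $M$ under a constant rank bound needs a further hypothesis. In even dimensions, $M$ has the rational cohomology of a rank one symmetric space if $d\ge6$ and its odd Betti numbers vanish [N]. In odd dimensions, $M$ is a rational sphere if $d\ge8$ and its odd Betti numbers vanish below the middle degree [KWW1]. The results of [KWW2] restrict the component groups of the isotropy groups. Without such hypotheses, the results on low-degree cohomology and the upper bounds on $\chi(M)$ required $d$ to grow at least logarithmically with $n$ [K1, AK1].

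*Symmetric spaces.* Partial results towards Theorem D(2) appear in [K1, AK2]. In even dimensions, [KWW1, N] leave only the odd complex quadrics, which rational cohomology cannot exclude. Brendle and Hung [BH] have announced a positively curved metric on $S^2\times S^2$, which shows that some hypothesis is needed.

We do not determine the middle cohomology of $M$ in general. We also do not show that the free action in Theorem A can be chosen linear. When $d$ is large compared with $\log n$, the range of degrees in [K1] is longer than ours.

## 2. Conventions and quoted results

For a closed subgroup $H\subset T$, each component of $M^H$ is totally geodesic and $T$-invariant. If $M$ is orientable, it is orientable and of even codimension [KWW1, §1]. If $n$ is also even, it contains a fixed point of $T$, by Berger's theorem. The action is real analytic in a suitable analytic structure, so the fixed sets, and the set $Z$, can be triangulated as subcomplexes.

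A *stratum* is a component of $M^K$ for a subtorus $K$. Its *rank* is the largest dimension of an orbit in it. A stratum of rank $r$ is a fixed component of a subtorus of codimension $r$. For a $T$-space $N$, let $N_i$ be the union of its orbits of dimension at most $i$. Thus $M_i$ is the union of the strata of rank at most $i$. The isotropy group of $x$ is $T_x$, with Lie algebra $\mathfrak t_x$.

**Fact 2.1.** *Let $M$ be orientable, $H\subset T$ a closed subgroup, and $C$ a component of $M^H$.*

(a) *If $n$ is odd and $\dim H\ge3$, then $C$ is an odd-dimensional rational homology sphere.*

(b) *If $\dim H\ge4$, then $C$ is a point or has the rational cohomology ring of a sphere or of a complex or quaternionic projective space.*

For connected $H$ these are [NW, Theorem B] and [N, Theorem A]. In general, fix $x\in C$. Choose $\dim H$ weights of $H$ on $T_xM$ with linearly independent differentials, and let $\Gamma$ be their common kernel. Then $H/\Gamma$ is a torus of dimension $\dim H$. It acts effectively on the component of $M^\Gamma$ through $x$, and $C$ is one of its fixed components.

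**Fact 2.2.** *Let $K$ be a subtorus with $\dim K\ge3$, and $F$ a component of $M^K$ of dimension $f>0$. There is a nontrivial character $\alpha$ of $K$ such that the component $N\supset F$ of $M^{\ker\alpha}$ has the following properties: $N\ne F$, all weights of the normal bundle of $F$ in $N$ are $\pm\alpha$, and $F\to N$ is $f$-connected.*

To see this, pass to the fixed component of the common kernel of three independent weights at $F$. The splitting theorem [KWW1, Theorem F and its corollary] then gives a closed subgroup $H\subset K$ whose fixed component at $F$ has exactly two normal weights $\alpha,\beta$ up to sign, and these are independent. Inside it, the fixed components of $\ker\alpha$ and $\ker\beta$ meet transversely along $F$. By Wilking's connectedness lemma [W, Theorem 2.1], the inclusion of their intersection in the smaller of the two is $f$-connected. In particular the intersection is $F$.

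**Fact 2.3** (Smith, Borel; see [AP]). *Let $T$ act on a closed rational homology sphere $C$. The fixed set of a subtorus is empty or a rational homology sphere of even codimension. A subtorus $K$ that fixes $C_1$ pointwise acts trivially on $C$.*

The last statement follows by applying Borel's formula
$$\dim C-\dim C^T=\sum_H(\dim C^H-\dim C^T)$$
to both $C$ and $C^K$. Here $H$ runs over the subtori of codimension one, and $\dim\emptyset=-1$.

The *index* of a critical point is the largest dimension of a subspace on which the Hessian is negative definite. Suppose $a<b$ are regular values of $f$, the set $f^{-1}[a,b]$ is compact, and all critical points in it have index at least $k$. Then $\{f\le b\}$ is obtained from $\{f\le a\}$, up to homotopy, by attaching cells of dimension at least $k$. Degenerate critical points are allowed [M2, §22].

We write $\operatorname{curv}(v,w)=\langle R(v,w)w,v\rangle$.

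## 3. Zeros of Killing fields

Berger found zeros of a Killing field by minimizing its length. We let the field vary as well, and estimate the index at every critical point.

**Proof of Theorem E(1).** Define $f(x,X)=|X(x)|^2$ on $M\times S$. Let $(x,X)$ be a critical point with value $\lambda>0$. Then $\nabla_vX\perp X(x)$ for all $v\in T_xM$, and $Y(x)\perp X(x)$ for all $Y\in T_XS$. So we have a linear map
$$X(x)^\perp\oplus T_XS\to X(x)^\perp,\qquad (v,Y)\mapsto\nabla_vX+Y(x).$$
Its kernel has dimension at least $d-1$.

Let $(v,Y)\ne0$ be in the kernel, and put $J(s)=(X+sY)(\exp_xsv)$. Killing fields are Jacobi fields along geodesics, so
$$J'(0)=0,\qquad J''(0)=-R(X,v)v+2\nabla_vY.$$
Since $X$ and $Y$ are commuting Killing fields,
$$\langle\nabla_vY,X\rangle=-\langle\nabla_XY,v\rangle=-\langle\nabla_YX,v\rangle=\langle\nabla_vX,Y\rangle=-|Y(x)|^2.$$
Along the curve $\big(\exp_xsv,\ (X+sY)/\|X+sY\|\big)$ we have $f=|J|^2/(1+s^2\|Y\|^2)$. Therefore
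$$\tfrac12f''(0)=-\operatorname{curv}(v,X(x))-2|Y(x)|^2-\lambda\|Y\|^2<0.$$

Thus every critical point outside $Z$ has index at least $d-1$. Hence $(M\times S,\{f\le a\})$ is $(d-2)$-connected for every regular value $a>0$. For small $a$, the set $\{f\le a\}$ lies in a neighbourhood that deformation retracts onto $Z$. The theorem follows. ∎

**Corollary 3.1.** *With any coefficients, $H^j(M_i,M_{i-1})=0$ for $j\le i-2$. Hence $H^j(M,M_i)$ and $H_j(M,M_i)$ vanish for $j\le i-1$. In particular, $M_1\ne\emptyset$ and $M_2$ is connected.*

The assertion $M_1\neq\emptyset$ is the theorem of Berger and Sugahara.

**Proof.** We use induction on $d$. There is nothing to prove for $i\le1$.

For $i<d$, the set $M_i\setminus M_{i-1}$ is the disjoint union of the sets $U=N\setminus N_{i-1}$, where $N$ runs over the strata of rank $i$. By induction, $H^j_c(U)=0$ for $j\le i-2$. This proves the claim for $i<d$.

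The isotropy algebra is constant on $U$, of dimension $d-i$. So the part of $(M\times S)\setminus Z$ over $U$ is $U\times S^{i-1}\times\mathbb R^{d-i}$, and its compactly supported cohomology vanishes in degrees at most $d-2$. The same then holds for the closed subset of $(M\times S)\setminus Z$ lying over $M_{d-1}$.

By Theorem E(1), this vanishing also holds for all of $(M\times S)\setminus Z$. By the long exact sequence it holds for the complementary open subset $(M\setminus M_{d-1})\times S$, and hence for $M\setminus M_{d-1}$. ∎

After dividing by the kernel of the action, the corollary applies to each component of each $M^H$.

## 4. The set $I$ is connected

Write $E(c)=\int_0^1|c'|^2$. We use vector fields whose covariant derivative is an action field. Related fields appear in Wilking's improvement of his connectedness lemma in the presence of a group action [W].

**Lemma 4.1.** *Let $g\in T$, and let $c:[0,1]\to M$ be piecewise smooth with $c(1)=gc(0)$. Let $V$ be a piecewise smooth field along $c$ with $V(1)=g_*V(0)$, and let $Y\in\mathfrak t$. Put*
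$$c_s(u)=e^{suY}\exp_{c(u)}(sV(u)).$$
*Then $c_s(1)=e^{sY}g\,c_s(0)$, and*
$$\tfrac12\tfrac{d^2}{ds^2}\Big|_{0}E(c_s)=\int_0^1|V'+Y|^2+2\langle Y,V'\rangle-\operatorname{curv}(V,c').\tag{4.1}$$
*If $V'=-Y\circ c$, the right side equals*
$$-\int_0^1\big(2|Y|^2+\operatorname{curv}(V,c')\big)\le0.\tag{4.2}$$

It will be important that $c$ need not be a geodesic.

**Proof.** The endpoint condition is immediate. Let $\beta(s,u)=\exp_{c(u)}(sV(u))$ and $J=\partial_u\beta+sY(\beta)$. Then $|c_s'|=|J|$. At $s=0$,
$$J=c',\qquad D_sJ=V'+Y,\qquad D_s^2J=R(V,c')V+2\nabla_VY.$$
Moreover
$$\langle\nabla_VY,c'\rangle=-\langle\nabla_{c'}Y,V\rangle=\langle Y,V'\rangle-\langle Y,V\rangle'.$$
The last term integrates to zero because $g_*Y=Y$. ∎

The form (4.2) is degenerate when some $Y\ne0$ vanishes along $c$. We remove this degeneracy by adding to the energy a small function of the holonomy.

**Proof of Theorem E(2).**

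*The pieces of $I$.* The set $I$ is a locally finite union of closed connected sets $C\times L$. Here $H$ is an isotropy group, $C$ is a component of $M^H$, and $L$ is a component of $\{X:e^X\in H\}$, which is an affine subspace of $\mathfrak t$. We call these sets the *pieces* of $I$. In particular, the components of $I$ are open in $I$.

*A finite-dimensional model.* Fix two points of $I$, and join them by a smooth path $(x_\tau,X_\tau)$ in $M\times\mathfrak t$. As $M$ is simply connected, there is a continuous family of smooth curves from $x_\tau$ to $e^{X_\tau}x_\tau$ that are constant for $\tau=0,1$ and have energy at most some $b$.

Choose $m$ with $(b+3)/m<\operatorname{inj}(M)^2$. On $M^m\times\mathfrak t$, with the product metric, define
$$E(x_0,\dots,x_{m-1},X)=m\sum_{i=0}^{m-1}\operatorname{dist}(x_i,e^{X/m}x_{i+1})^2,\qquad x_m=x_0.$$
This function is smooth on $\Omega=\{E<b+3\}$. We identify a point of $\Omega$ with the pair $(c,X)$, where $c$ is the broken geodesic with $c(i/m)=e^{iX/m}x_i$. Then $c(1)=e^Xc(0)$, and $E$ is the energy of $c$.

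The zero set of $E$ is a copy of $I$, and our two points are joined by a path in $\{E\le b\}$. Translation of $X$ by the lattice $m\ker(\mathfrak t\to T)$ changes neither $c$ nor $e^X$. Sublevel sets of $E$ are compact modulo this lattice.

Given $(V,Y)$ as in Lemma 4.1, with $g=e^X$, the points
$$e^{-i(X+sY)/m}c_s(i/m)=e^{-iX/m}\exp(sV(i/m))$$
move along geodesics. Together with $X+sY$ they form a geodesic in $\Omega$, whose initial velocity we also denote by $(V,Y)$. Along this geodesic $E\le E(c_s)$, with equality at $s=0$. Hence, **at every point of $\Omega$**, the value of $\frac12\operatorname{Hess}E$ on $(V,Y)$ is at most the right side of (4.1).

*The perturbation.* Fix $0<a<1$. Let $\kappa>0$ be a lower bound for the sectional curvature, and choose $0<\eta<\pi$ with $\eta^2<\kappa a$. Choose a trigonometric polynomial $\psi(\theta)=\sum a_k\cos k\theta$ with
$$\psi''(\theta)<0\quad\text{for }\eta\le|\theta|\le\pi.$$
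For example, take $\psi''+1$ to be a Fejér kernel of high order.

For $(c,X)\in\Omega$, let $h=\mathcal P_c^{-1}\circ(e^X)_*\in O(T_{c(0)}M)$, where $\mathcal P_c$ is parallel transport along $c$. Put $\varphi=\sum a_k\operatorname{tr}h^k$. This is the sum of $\psi(\theta)$ over the eigenvalues $e^{i\theta}$ of $h$. It is smooth, bounded and lattice invariant.

**Claim.** *For small $\varepsilon>0$, every critical point of $E+\varepsilon\varphi$ in $\{a\le E\le b+2\}$ has index at least $2$.*

Suppose not. Then there are $\varepsilon_k\to0$ and critical points $z_k=(c_k,X_k)$ of $E+\varepsilon_k\varphi$ in this set, each of index at most $1$. We may assume that $z_k\to z=(c,X)$. The point $z$ is critical for $E$ and has index at most $1$. In particular, $c$ is a geodesic with $|c'|^2\ge a$.

First we record a restriction on the holonomy $h$ at $z$:

$(*)$ If $h$ rotates a plane $\Pi\perp c'(0)$ through an angle $\theta\in[-\pi,\pi]$, then $|\theta|>\eta$.

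Indeed, for $v\in\Pi$, rotate $v$ through $u\theta$ and transport the result parallel to $c(u)$. This gives a field $V(u)$ with $V(1)=(e^X)_*V(0)$. With $Y=0$, the value of (4.1) is at most $(\theta^2-\kappa a)|v|^2$. So $|\theta|\le\eta$ would force index at least $2$.

Next consider the pairs $(V,Y)$ along $c_k$ that satisfy
$$V'=-Y\circ c_k,\qquad V(1)=(e^{X_k})_*V(0),\qquad V(0)\perp c_k'(0).$$
The first equation determines $V$ from the $n+d$ parameters $(V(0),Y)$. The other two impose at most $n+1$ conditions. So the solutions form a subspace of $T_{z_k}\Omega$ of dimension at least $d-1\ge2$.

Since the index at $z_k$ is at most $1$, this subspace contains a unit vector $\xi_k$ with
$$\operatorname{Hess}E(\xi_k,\xi_k)+\varepsilon_k\operatorname{Hess}\varphi(\xi_k,\xi_k)\ge0.$$
The first term is nonpositive by (4.2). Hence $\operatorname{Hess}\varphi(\xi_k,\xi_k)\ge0$, and $\operatorname{Hess}E(\xi_k,\xi_k)\to0$.

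A subsequence converges to a nonzero solution $\xi=(V,Y)$ of the same equations along $c$, with
$$\operatorname{Hess}E(\xi,\xi)=0,\qquad\operatorname{Hess}\varphi(\xi,\xi)\ge0.$$
By (4.2), $Y$ vanishes along $c$ and $V$ is tangent to $c$. Then $V$ is parallel and $V(0)\perp c'(0)$, so $V=0$. Thus $Y\ne0$, and the geodesic in $\Omega$ with velocity $\xi$ is $(c,X+sY)$.

Along this geodesic the holonomy is $h\circ(e^{sY})_*$. The two factors commute, because $e^{sY}$ fixes $c$ pointwise and commutes with $e^X$. The orthogonal complement in $T_{c(0)}M$ of the fixed space of the flow $(e^{sY})_*$ is nonzero and perpendicular to $c'(0)$. It splits into planes on which $h\circ(e^{sY})_*$ is a rotation through $\theta_j+s\omega_j$, with $\omega_j\neq0$. By $(*)$,
$$\operatorname{Hess}\varphi(\xi,\xi)=2\sum_j\omega_j^2\,\psi''(\theta_j)<0.$$
This contradiction proves the claim.

*Conclusion.* Take $\varepsilon$ as in the claim with $|\varepsilon\varphi|<a/2$, and put $G=E+\varepsilon\varphi$. Choose regular values $a'\in(3a/2,5a/2)$ and $b'\in(b+\frac12,b+\frac32)$ of $G$. Morse theory on the quotient by the lattice shows that $\{G\le b'\}$ is obtained from $\{G\le a'\}$ by attaching cells of dimension at least $2$. So our two points are joined by a path in $\{G\le a'\}\subset\{E\le3a\}$.

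By compactness modulo the lattice, distinct components of $\{E=0\}$ have distance at least some $\delta>0$. For small $a$, the set $\{E\le3a\}$ lies within $\delta/3$ of $\{E=0\}$. Hence the two points lie in the same component of $I$. ∎

## 5. Fixed sets in odd dimensions

We prove Theorem B(1). Let $M$ be simply connected, $n$ odd and $d\ge6$.

For an affine subspace $L\subset\mathfrak t$, let $M^L$ be the common fixed set of the elements $e^X$ with $X\in L$. If $\operatorname{codim}L\le3$, these elements generate a closed subgroup of dimension at least $3$. By Fact 2.1, each component of $M^L$ is then an odd-dimensional rational sphere.

Let $I'=\{(x,X)\in I:x\in M_1\}$. For $p=(x,X)\in I'$ put
$$x_p=x,\qquad L_p=X+\mathfrak t_x,\qquad \nu_p=\text{the annihilator of }\mathfrak t_x\text{ in }\mathfrak t^*.$$
Thus $\dim\nu_p=\operatorname{codim}L_p\le1$.

Write $p\sim q$ if $x_p$ and $x_q$ lie in one component $C$ of $M^L$, for some nonempty affine subspace $L\subset L_p\cap L_q$ of codimension at most $3$ in $\mathfrak t$. This relation is symmetric but need not be transitive. We have
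$$p\sim q\ \Longrightarrow\ x_p,\ x_q\text{ lie in one component of }M^{L_p\cap L_q}.\tag{5.1}$$
Indeed, let $K$ be the identity component of $T_{x_p}\cap T_{x_q}$, so that $L_p\cap L_q=L+\mathfrak k$. Then $C^K$ contains both points and lies in $M^{L_p\cap L_q}$. It is connected by Fact 2.3.

**Step 1.** *If $p\sim e\sim q$ and $L_p\cap L_e\cap L_q\neq\emptyset$, then $p\sim q$.*

Take $L=L_p\cap L_e\cap L_q$ and apply (5.1) twice.

The triple intersection is nonempty whenever two of the subspaces meet and the $\nu$ of the third is not contained in the sum of the other two. In particular,
$$e\sim p\sim q,\quad\nu_e\not\subset\nu_p+\nu_q\quad\Longrightarrow\quad e\sim q.\tag{5.2}$$

**Step 2.** *If $p\in I'$ and $K\subset T_{x_p}$ is a nontrivial subtorus, there is $e\sim p$ such that $K$ does not fix $x_e$.*

Choose a $T_{x_p}$-invariant tangent plane $\Pi$ at $x_p$ on which $K$ acts nontrivially. There is an affine hyperplane $L$ of $L_p$ such that $e^X$ acts trivially on $\Pi$ for all $X\in L$. The component $C$ of $M^L$ through $x_p$ is a rational sphere on which $K$ acts nontrivially. By Fact 2.3, some $y\in C_1$ is not fixed by $K$. Take $e=(y,X)$ with $X\in L$.

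Consequently, if $W\ne\mathfrak t^*$ is a sum of spaces $\nu_q$ that includes $\nu_p$, there is $e\sim p$ with $\nu_e\not\subset W$.

**Step 3.** *Any two points of $I'$ are joined by a finite chain of relations $\sim$.*

By Theorem E(2), any two pieces of $I$ are joined by a finite chain of intersecting pieces. Two pieces that meet have a point of $I'$ in common, since every component of every fixed set meets $M_1$. So it suffices to treat two points of $I'$ in one piece $C\times L$.

By Corollary 3.1, $C_2$ is connected. It is a finite union of components $D$ of sets $C^K$, where $K$ is a subtorus of codimension at most $2$. Again, two of these that meet have a point of $M_1$ in common. Finally, if $p,q\in I'\cap(D\times L)$, then $p\sim q$ by means of the subspace $L+\mathfrak k$.

**Step 4.** *For all $p,q\in I'$ there is $e$ with $p\sim e\sim q$ and $\nu_e\not\subset\nu_p+\nu_q$.*

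For $q=p$ this follows from Step 2. Suppose that $e$ works for $(p,q)$ and that $q\sim q'$. By Step 2, choose $e'\sim q$ with
$$\nu_{e'}\not\subset\nu_p+\nu_e+\nu_q+\nu_{q'}.$$
Three applications of (5.2) give $e'\sim q'$, then $e'\sim e$, and then $e'\sim p$. So $e'$ works for $(p,q')$. Step 3 completes the induction.

**Conclusion.** Let $t=e^X$. Given two components of $M^t$, choose points $x,y\in M_1$ in them, and put $p=(x,X)$ and $q=(y,X)$. Then $X\in L_p\cap L_q$. Steps 4 and 1 give $p\sim q$. By (5.1), $x$ and $y$ are connected inside $M^{L_p\cap L_q}\subset M^t$. This proves Theorem B(1). ∎

## 6. Homology spheres and the proofs of Theorems A and B

In the next lemma we extend the orientation class by writing it as a product. This device is used with rational coefficients in [NW]. A related passage from rational to integral spheres, in even dimensions, appears in [KWW1, §3].

**Lemma 6.1.** *Let $M$ be orientable, and suppose that each $M^t$, $t\in T$, is connected or finite. If $K$ is a subtorus with $\dim K\ge3$ and $F=M^K$ has dimension $f>0$, then $F$ is an integral homology sphere.*

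**Proof.** A closed subgroup of $T$ with cyclic component group has a topological generator, so the hypothesis applies to its fixed set. In particular $F$ is connected.

Take $\alpha$ and $N$ from Fact 2.2. The circle $Q=K/\ker\alpha$ acts on $N$. For each prime $p$, the set $M^{\ker(p\alpha)}$ is connected, lies in $N$, and coincides with $F$ near $F$. Hence it equals $F$. So $Q$ acts freely on $N\setminus F$.

Suppose that $H^i(F;\mathbb F_p)\ne0$ for some prime $p$ and some $0<i<f$. By Poincaré duality, a generator $u\in H^f(F;\mathbb F_p)$ is a product of two classes of degree less than $f$. The restriction
$$H^*_Q(N;\mathbb F_p)\to H^*_Q(F;\mathbb F_p)=H^*(F;\mathbb F_p)[\tau]$$
is an isomorphism in degrees less than $f$. So both factors extend to $N$, and $u$ extends to a class $\tilde u$.

Let $2r$ be the codimension of $F$ in $N$. Remove an invariant open tube about $F$ and divide by $Q$. The result is a compact orientable manifold whose boundary is a $\mathbb{CP}^{r-1}$-bundle over $F$. The class $\tilde u\tau^{r-1}$ is defined on this manifold and is nonzero on the fundamental class of its boundary. This is impossible. ∎

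**Lemma 6.2.** *Let $d\ge5$. Suppose that $M^K$ is empty or an integral homology sphere, possibly $S^0$, for each subtorus $K$ with $\dim K\ge3$. Suppose also that no nontrivial subtorus fixes $M_1$ pointwise. Then $\tilde H_j(M;\mathbb Z)=0$ for $j\le d-5$.*

**Proof.** Choose $y_1,\dots,y_l\in M_1$ whose isotropy groups have finite intersection. For a nontrivial subtorus $K$, let $y_k$ be the first of these points that $K$ does not fix, and let $K'$ be the identity component of $K\cap T_{y_k}$. Then
$$\dim K'=\dim K-1,\qquad M^{K'}\supsetneq M^K,\qquad y_1\in M^{K'}.$$

We claim that $K_1\supset K_2$ implies $K_1'\supset K_2'$. Let $y_k$ be the point selected for $K_1$. If $K_2$ fixes $y_k$, then $K_2\subset K_1'$. Otherwise $y_k$ is also the point selected for $K_2$. The claim follows in both cases.

Triangulate $M$ so that all the sets $M^K$ are subcomplexes. For a simplex $\sigma$ of $M_{d-4}$, let $K_\sigma$ be the largest subtorus fixing it pointwise, so that $\dim K_\sigma\ge4$. Put $\Phi(\sigma)=M^{K_\sigma'}$. This is a homology sphere of dimension greater than $\dim\sigma$, and it contains $\sigma$ and $y_1$. If $\sigma'$ is a face of $\sigma$, then $\Phi(\sigma')\subset\Phi(\sigma)$.

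Since $\tilde H_{\dim\sigma}(\Phi(\sigma))=0$, the usual acyclic carrier induction gives a chain homotopy from the inclusion $M_{d-4}\to M$ to the constant map $y_1$. So the inclusion is zero on reduced homology. By Corollary 3.1, it is surjective on homology in degrees at most $d-5$. ∎

**Proof of Theorem B.** Part (1) was proved in Section 5. Part (2) follows from Lemma 6.1. By Step 2 of Section 5, no nontrivial subtorus fixes $M_1$ pointwise. Lemma 6.2 and the Hurewicz theorem give part (3). ∎

**Proof of Theorem A.** If $n$ is even, then $|\pi_1(M)|\le2$ by Synge's theorem. Let $n$ be odd. The group $\pi=\pi_1(M)$ is finite, and a finite cover of $T$ acts effectively on the universal cover $\tilde M$, commuting with $\pi$.

By Corollary 3.1, some subtorus $K$ of codimension one has a fixed point in $\tilde M$. By Theorem B, $\tilde M^K$ is an integral homology sphere, and $\pi$ acts freely on it. By Smith's theorem $\pi$ contains no $\mathbb Z_p\times\mathbb Z_p$, so its abelian subgroups are cyclic. By Milnor's theorem [M1], its involutions are central. A finite group with these two properties acts freely on a sphere [MTW]. ∎

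## 7. Even dimensions

We prove Theorem C. Let $M$ be simply connected, $n$ even and $d\ge8$. Cohomology in this section has rational coefficients.

### 7.1. The case $\chi(M)=2$

By Fact 2.1, each component of $M^T$ is a point or has $\chi\ge2$. Every component $C$ of a fixed set $M^t$ meets $M^T$, and $\chi(C)=\chi(C^T)$. By the localization formula, a torus action on a closed orientable manifold of positive dimension cannot have exactly one fixed point. So $C$ is a point or $\chi(C)\ge2$. In particular, $\chi(M)\ge2$.

Suppose that $\chi(M)=2$. Since $\chi(M^t)=\chi(M^T)=2$, each $M^t$ is connected or consists of two points. No nontrivial subtorus fixes $M_1$ pointwise, because the weight spaces at a fixed point of $T$ exponentiate into $M_1$. Lemmas 6.1 and 6.2 show that $M$ is $(d-5)$-connected.

From now on, assume that $\chi(M)\ge3$.

### 7.2. Small strata

The analysis of edges below follows the approach of Hsiang and Su as developed in [KWW1]. Corollary 3.1 takes the place of the assumption on odd Betti numbers made there.

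Let $R=H^*(BT)$. For a prime $\mathfrak p\subset R$, let $K(\mathfrak p)$ be the subtorus cut out by the linear forms in $\mathfrak p$. Its codimension is at most the height of $\mathfrak p$. For a closed $T$-manifold $N$, the localization theorem [AP] says that
$$H_T^*(N)_{\mathfrak p}\cong H_T^*(N^{K(\mathfrak p)})_{\mathfrak p}.$$

Suppose that $H^*(N)$ is generated by one class of even degree $q(N)>0$. Then $H_T^*(N)$ is free over $R$, and any lift $x$ of the generator generates it as an $R$-algebra. For a component $F$ of $N^T$, let $x(F)\in R$ be the restriction of $x$ to a point of $F$. We need two consequences of localization.

**(L1)** *Two components $F,F'$ of $N^T$ lie in one component of $N^{K(\mathfrak p)}$ if and only if $x(F)-x(F')\in\mathfrak p$.*

If they lie in one component, the two values agree in $H^*(BK(\mathfrak p))$. If they do not, some polynomial in $x$ over $R_{\mathfrak p}$ takes the value $1$ at $F$ and $0$ at $F'$. Then the difference is a unit of $R_{\mathfrak p}$.

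**(L2)** *Let $N'$ be a component of $N^K$ of positive dimension with singly generated cohomology, where $K$ is a subtorus. Then $q(N')\le q(N)$. If both equal $q$, then $H^q_T(N)\to H_T^q(N')$ is an isomorphism.*

Indeed, the restriction of $x$ generates $H^*(N')\otimes\operatorname{Frac}H^*(BK)$. So it has a nonzero component in $H^{q(N')}(N')\otimes H^*(BK)$.

Call a stratum of $M$ an *edge* if its rank is at most $1$, and *small* if its rank is at most $4$. Fact 2.1(b) applies to all small strata. A connected union of strata lies in a unique smallest stratum, its *span*. The rank of the span is at most the sum of the ranks.

In a small stratum, any two fixed components lie on a common edge. This follows from (L1), since $x(F)-x(F')$ lies in a prime of height at most one. Two edges that meet span a small stratum, so lying on a common edge is an equivalence relation on the components of $M^T$. Now $M_2$ is connected, and two strata that meet have a fixed point in common. Therefore **any two components of $M^T$ lie on a common edge.**

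**Lemma 7.1.** *There are $q\in\{2,4\}$ and a stratum $B$ of positive dimension and rank at most $2$ such that $q(N)=q$ for every small stratum $N\supset B$.*

**Proof.** First, no small stratum is a rational sphere of dimension at least $6$. Otherwise, choosing at most three weights at a fixed point gives such a stratum of rank at most $3$. Since $\chi(M)\ge3$, there is a fixed component outside it. Join the two by an edge. The span is small and has $\chi\ge3$, so its generator has degree at most $4$. This contradicts (L2).

Thus $q(N)\in\{2,4\}$ for all small $N$ of positive dimension. If some stratum $B$ of rank at most $2$ has $q(B)=4$, we are done by (L2).

Otherwise every stratum $D$ of rank at most $2$ satisfies $\dim D=2\chi(D)-2$. Let $N$ be small, and fix a component $F$ of $N^T$. Every other component $F'$ of $N^T$ lies on exactly one edge through $F$. Indeed, two such edges lie in a stratum of rank at most $2$, and there the nonzero linear form $x(F)-x(F')$ determines the edge, by (L1). Summing over the edges $D$ with $F\subset D\subset N$ gives
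$$\dim N-\dim F=\sum_D(\dim D-\dim F)=2\sum_D(\chi(D)-\chi(F))=2\chi(N)-2\chi(F).$$
So $\dim N=2\chi(N)-2$. We may take $q=2$ and any $B$ of rank one. ∎

### 7.3. A global generator

Fix a lift $x_B\in H^q_T(B)$ of a generator. By (L2), it extends uniquely to a generator $x_N\in H_T^q(N)$ for each small $N\supset B$. These extensions are compatible with inclusions.

Fix a component $F_0$ of $B^T$. For each component $F$ of $M^T$, choose an edge $D_F\supset F_0\cup F$. Define $x\in H^q_T(M^T)$ by letting $x|_F$ be the restriction of the generator on the span of $B\cup D_F$.

For every small $N\supset B\cup F$ we then have $x_N|_F=x|_F$. To see this, choose an edge $D\subset N$ containing $F_0\cup F$. The span of $B\cup D$ lies in $N$, and the span of $B\cup D\cup D_F$ is small. Compatibility with inclusions gives the equality.

Let $A=R[x]\subset H^*_T(M^T)$. This algebra is torsion-free, and $x$ is integral over the normal domain $R$. Hence $A$ is free over $R$, with a basis $1,x,\dots,x^k$.

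**Lemma 7.2.** *Restriction to $M^T$ defines a map $\rho:H^*_T(M)\to A$. It is an isomorphism at every prime of height at most $d-4$.*

**Proof.** Let $\mathfrak p$ have height at most one. Then
$$H^*_T(M)_{\mathfrak p}=\prod_DH_T^*(D)_{\mathfrak p},$$
where the components $D$ of $M^{K(\mathfrak p)}$ are edges. Each $D$ lies in a small stratum containing $B$. So each factor embeds in $H^*_T(D^T)_{\mathfrak p}$ and is generated by the restriction of $x$.

Let $F,F'$ be fixed components in different components of $M^{K(\mathfrak p)}$. Applying (L1) to the span of $B\cup D_F\cup D_{F'}$ gives $x(F)-x(F')\notin\mathfrak p$. On the factor of $D$, the element $x$ is annihilated by a power of $\prod_{F\subset D}(X-x(F))$, and these polynomials are pairwise comaximal in $R_{\mathfrak p}[X]$. By the Chinese remainder theorem, restriction identifies $H^*_T(M)_{\mathfrak p}$ with $A_{\mathfrak p}$.

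A free $R$-module is the intersection of its localizations at the primes of height one. So the image of $H^*_T(M)$ lies in $A$.

If $\mathfrak p$ has height at most $d-4$, then $H_T^*(M)_{\mathfrak p}$ is free, by localization and Fact 2.1(b). The determinant of $\rho_{\mathfrak p}$ lies in no prime of height one, so it is a unit. ∎

In particular, $k+1=\dim H^*(M^T)=\chi(M)$.

### 7.4. End of the proof

The filtration by the sets $M_i$ gives a spectral sequence converging to $H^*_T(M)$, with columns $E_1^i=H_T^*(M_i,M_{i-1})$. Allday, Franz and Puppe [AFP, Theorem 1.2] prove that, for a closed oriented $T$-manifold,
$$E_2^i\cong\operatorname{Ext}^i_R(H_T^*(M),R),$$
up to a shift of degree. For $i=0$ the shift is by $n$.

By Lemma 7.2, the kernel and cokernel of $\rho$ are supported in codimension at least $d-3$. So their modules $\operatorname{Ext}^i_R(-,R)$ vanish for $i\le d-4$. It follows that
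$$E_2^0\cong\operatorname{Hom}_R(A,R)\ \text{(shifted by }n),\qquad E_2^i=0\quad\text{for }1\le i\le d-5.$$

The free module $E_2^0$ is the image of $H^*_T(M_1)$ in $H_T^*(M^T)$. It agrees with $A$ at all primes of height at most one, so it equals $A$. Comparing the degrees $qj$ and $n-qj$ of the two bases gives $n=qk$. Thus $\chi(M)=\chi(P)$, where $P=\mathbb{CP}^k$ if $q=2$ and $P=\mathbb{HP}^k$ if $q=4$.

By Corollary 3.1 and the Serre spectral sequence, $E_1^i$ vanishes in total degrees at most $i-2$. So every column $E_2^i$ with $i\ge1$ vanishes in total degrees at most $d-6$. Hence the edge map $\rho$ is bijective in degrees at most $d-7$ and injective in degree $d-6$.

Finally, consider the Serre spectral sequence of the principal $T$-bundle $M\times ET\to M\times_TET$. Its second page is the Koszul complex $H_T^*(M)\otimes H^*(T)$. By the previous paragraph, in total degrees at most $d-7$ this complex has the same cohomology as $A\otimes H^*(T)$. That cohomology is $A/R^{>0}A$, and it lies in the bottom row. So in these degrees
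$$H^*(M)\cong A/R^{>0}A=\mathbb Q[x]/(x^{k+1})=H^*(P),$$
compatibly with products. This proves Theorem C. ∎

## 8. Elliptic manifolds and symmetric spaces

### 8.1. Proof of Theorem D(1)

We use the localization method of Allday [A]. Choose a subtorus $K$ of dimension $d-1\ge5$ with a fixed point, and put $R_K=H^*(BK;\mathbb Q)$.

Let $\Lambda V$ be the minimal model of $M$, with even generators $x_1,\dots,x_a$ and odd generators $y_1,\dots,y_b$. The Borel fibration has a model $(R_K\otimes\Lambda V,D)$. The fixed point gives an augmentation to $R_K$, so we may assume that $DV\subset R_K\otimes\Lambda^+V$. Write
$$Dy_j=f_j+\cdots,\qquad Dx_i=\sum_lc_{il}\,y_l+\cdots,$$
where $f_j,c_{il}\in R_K[x_1,\dots,x_a]$ and the omitted terms contain at least two odd generators.

Evaluating $R_K$ at $\xi\in\mathfrak k\otimes\mathbb C$ gives an augmented $\mathbb Z_2$-graded differential algebra $\mathcal A_\xi$. The evaluation form of the localization theorem [AP, §3.5] says that
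$$H(\mathcal A_\xi)\cong H^*(M^{K_\xi};\mathbb C),$$
where $K_\xi$ is the smallest subtorus whose complexified Lie algebra contains $\xi$. Call $\xi$ *good* if $\dim K_\xi\ge3$. The remaining $\xi$ lie in countably many complex planes.

Let $\xi$ be good. By Theorem B, there is a quasi-isomorphism $\Lambda(z)\to\mathcal A_\xi$ with $z$ odd. Adjoining contractible pairs of generators makes it surjective. It then has an augmentation-preserving section, because the differential of each generator of $\mathcal A_\xi$ involves only earlier generators. Passing to indecomposables, we obtain:

$(**)$ The cohomology of $V\otimes\mathbb C$ under the linear part of the differential is zero in even degree and has dimension at most one in odd degree.

Next we show that this linear part vanishes on the $x_i$. The terms of $D^2y_j=0$ that are linear in the odd generators show that each vector field $\sum_ic_{il}(\xi,x)\,\partial/\partial x_i$ preserves the ideal generated by the $f_j(\xi,x)$.

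By ellipticity, the quotient of $\mathbb C[x]$ by this ideal is finite-dimensional for $\xi=0$ [FHT, §32]. By the graded Nakayama lemma, it is finite-dimensional for every $\xi$. So $x=0$ is an isolated zero of the ideal, and the flows of these vector fields fix it. Hence $c_{il}(\xi,0)=0$.

By $(**)$, the $a\times b$ matrix $\big(\partial f_j/\partial x_i\big)(\xi,0)$ therefore has rank $a$ for all good $\xi$, and $b\le a+1$. By minimality the matrix vanishes at $\xi=0$.

If $a\ge1$, the locus where its rank is less than $a$ is thus nonempty. By the standard bound for determinantal varieties, it has codimension at most $b-a+1\le2$. So it has dimension at least $3$, and it contains a good point. This is a contradiction. Hence $a=0$ and $b\le1$, and $M$ is a rational sphere. ∎

### 8.2. Proof of Theorem D(2)

Suppose that $M$ is homotopy equivalent to a compact symmetric space of rank at least two. Then $M$ is rationally elliptic. If $n$ is odd, $M$ is a rational sphere by part (1). If $n$ is even, then $\chi(M)>0$, so the odd Betti numbers vanish [FHT, §32]. By [N, Corollary D], $M$ is then a rational sphere or projective space.

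The simply connected compact symmetric spaces of higher rank with singly generated rational cohomology are $SU(3)/SO(3)$, $G_2/SO(4)$, and the quadrics $SO(m+2)/(SO(2)\times SO(m))$ with $m\ge3$ odd; see [KZ]. Since $n\ge2d-1\ge11$ [GS], only the quadrics remain. So $M$ is a rational $\mathbb{CP}^m$, and a generator $x\in H^2(M;\mathbb Z)$ satisfies
$$\langle x^m,[M]\rangle=\pm2.$$

Lift $x$ to the Chern class of an equivariant line bundle. Let $F_i$ be the components of $M^T$, put $m_i=\chi(F_i)$, and let $w_i$ be the character of $T$ on the fibres over $F_i$. The $w_i$ are distinct, by (L1).

Let $H\subset T$ be closed of codimension at most $2$, and let $C$ be a component of $M^H$ of positive dimension. Then $C$ contains two of the $F_i$, or one of positive dimension. In either case $x|_C$ is rationally nonzero. By Fact 2.1(b), $C$ is a rational complex projective space with generator $x$. Thus
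$$\tfrac12\dim C+1=\sum_{F_j\subset C}m_j,\tag{8.1}$$
and this also holds when $C$ is a point. The $w_i$ are not collinear: otherwise (L1) and (8.1) would show that a subtorus of codimension one acts trivially.

*The weights at $F_i$.* For $i\ne j$, let $\Delta_{ij}$ be the set of positive integers $\mu$ such that $(w_j-w_i)/\mu$ is a character whose kernel has $F_i$ and $F_j$ in one fixed component. This set is nonempty by (L1). We claim that if $w_i,w_j,w_l$ are not collinear, then
$$\mu\in\Delta_{ij},\ \ \mu'\in\Delta_{il}\quad\Longrightarrow\quad\gcd(\mu,\mu')\in\Delta_{jl}.\tag{8.2}$$

Put $\beta=(w_j-w_i)/\mu$, $\beta'=(w_l-w_i)/\mu'$ and $H=\ker\beta\cap\ker\beta'$. One component $C$ of $M^H$ contains $F_i$, $F_j$ and $F_l$. Let $K$ be the identity component of $\ker(w_l-w_j)$. By (L1) applied to $C$, the components $F_j$ and $F_l$ lie in one component of $M^{HK}$. The characters trivial on $HK$ are the elements of $\mathbb Z\beta+\mathbb Z\beta'$ proportional to $w_l-w_j=\mu'\beta'-\mu\beta$. They are generated by $(w_l-w_j)/\gcd(\mu,\mu')$. This proves (8.2).

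Now let $\mu$ be the least element of $\bigcup\Delta_{ij}$. By (8.2), if $\mu$ belongs to the set of one side of a nondegenerate triangle, it belongs to the sets of the other two sides and divides all their elements. Since the $w_i$ are not collinear, any two pairs are linked by a chain of such triangles. So $\mu$ lies in every $\Delta_{ij}$ and divides all its elements.

Put $\alpha_{ij}=(w_j-w_i)/\mu$, and let $\beta$ be a nontrivial character. If $F_i$ and $F_j$ lie in one component of $M^{\ker\beta}$, then $w_j-w_i$ is trivial on $\ker\beta$. It follows that they lie in one component exactly when $\alpha_{ij}\in\mathbb Z\beta$.

By (8.1), the number of normal weights at $F_i$ that lie in $\mathbb Z\beta$ is therefore the sum of the $m_j$ over those $j\ne i$ with $\alpha_{ij}\in\mathbb Z\beta$. By Möbius inversion, the normal weights at $F_i$ are, up to sign, the $\alpha_{ij}$ with multiplicities $m_j$.

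*The contradiction.* Apply the localization formula to $(x-w_i)^{m_i-1}\prod_{j\ne i}(x-w_j)^{m_j}$. Only $F_i$ contributes, and we get
$$\pm2=\langle x^m,[M]\rangle=\pm\,\mu^{\sum_{j\ne i}m_j}\,\langle x^{m_i-1},[F_i]\rangle.$$
The exponent of $\mu$ is at least $2$. Hence $\mu=1$ and $\langle x^{m_i-1},[F_i]\rangle=\pm2$. In particular, $f=\dim F_i=2m_i-2$ is positive.

Apply Fact 2.2 to $F_i$, with $K=T$, to obtain $\alpha$ and $N$. By (8.1), $N$ contains another component $F_j$. Then $w_j-w_i=\alpha_{ij}$ is a normal weight at $F_i$ lying in $\mathbb Z\alpha$, so it equals $\pm\alpha$.

Twist the line bundle by $-w_i$. Its restriction to $N$ is then equivariant for the circle $Q=T/\ker\alpha$. Let $y\in H^2_Q(N;\mathbb F_2)$ be its first Chern class modulo $2$. The class $y^{f/2}$ restricts to zero on $F_i$, since $\langle x^{f/2},[F_i]\rangle$ is even. As $F_i\to N$ is $f$-connected, restriction is injective in degree $f$. So $y^{f/2}=0$.

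But at a point of $F_j$, the class $y$ restricts to the polynomial generator of $H^*(BQ;\mathbb F_2)$. This contradiction proves Theorem D. ∎
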